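\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sT}{\mathsf T}\newcommand{\sU}{\mathsf U}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}{Hypothesis}

\begin{document}
\title{Intermingled basins of chaotic attractors in generic one-parameter families of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Intermingled basins are usually attributed to symmetries or invariant submanifolds. We show that they occur without such constraints when a single parameter is varied. On every closed manifold of dimension at least five, and for every $k$, there is an open set of one-parameter families of diffeomorphisms in which the generic family has, for a Cantor set of parameters, $k$ SRB measures with intermingled basins. The Hausdorff codimension of the phenomenon can be made arbitrarily small. Riddled basins occur in every member of an open set of one-parameter families, for a set of parameters of dimension close to one.
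\end{abstract}

\section{Introduction}

If several basins of attraction meet every open subset of a region in positive volume, then no measurement of an initial condition in that region decides the fate of its orbit. This phenomenon was discovered by Alexander, Yorke, You and Kan \cite{AYYK}, and Kan \cite{Kan} found it in an open set of diffeomorphisms of a manifold with boundary. Its scaling laws were proposed in \cite{Ott} and treated rigorously by Keller \cite{Keller}, see also \cite{GK}. In all these works the attractors lie in invariant submanifolds, which in applications come from a symmetry \cite{LGYV}.

This raises the question whether intermingled basins can be met at all in systems without special structure. The published evidence is negative. For dynamically coherent partially hyperbolic diffeomorphisms of $\TT^3$ with compact centre leaves, Ures and V\'asquez \cite{UV} proved that intermingled basins of physical measures with negative centre exponent force the existence of periodic tori and are not robust. Dolgopyat, Viana and Yang \cite{DVY} described how the physical measures of Kan-type examples collapse under perturbation. Examples with any finite number of attractors \cite{BP,DVY}, and the further examples in \cite{FH,FHS,MW,vS}, are specially constructed maps. We know of no published example that survives in generic families of diffeomorphisms of a closed manifold.

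Here we show that one parameter is enough, whatever the number of attractors. Each attractor is kept in a boundary crisis \cite{GOY} with a horseshoe whose stable set has almost full dimension, so that the crisis costs very little codimension. One orbit of the attractor is caught by the horseshoe, while all its neighbours fall through gaps and return. Different attractors constrain the parameter at different scales, and so they can share it. The main difficulty is to let a part of every open set escape although the attractor does not. For this we press a piece of the attractor, together with the open set, onto a paraboloid. We then steer a stable leaf until it touches the paraboloid at a point of the open set.

Several tools are borrowed. Persistent intersections of Cantor sets go back to Newhouse \cite{New}. The steering is a covering argument as for the blenders of Bonatti and D\'iaz \cite{BD}, applied to tangent planes in the spirit of \cite{BBD,BR}. The reduction to skew products follows \cite{HPS,IN}, and the physical measures are obtained as in \cite{BV,DVY}.

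The rest of this section sets up the model and its perturbations. Section 2 contains a criterion for intermingledness and the three theorems. They are proved in Section 3.

\subsection{The basic model}

Fix $k\ge2$ and $d\ge3$. The phase space has dimension $d+2$. The letter $C$ denotes constants depending only on $k$ and $d$. We choose, in this order, a small $\lambda>0$, a large even integer $N$ and a small $\kappa>0$.

Let $\cA=\{-1,1\}^d\cup\{\sA,\sB,\sT,\sU\}$ and $L=1000d$. Give each letter $\sigma\in\cA$ a \emph{level} $\ell_\sigma\in\{L,2L,\dots\}$. The levels are pairwise different, except that $\ell_\sA=\ell_\sB$, and $R_0:=\ell_\sT$ is the largest one. Put $R=10^4R_0$, $c_i=10Ri$, $X=\{x\in\R^d:|x|\le2\}$ and
\[
V=\TT\times X\times[c_1-2R,c_k+2R],\qquad V_i=\TT\times X\times[c_i-R,c_i+R]\quad(1\le i\le k).
\]
Points are written $(\omega,v)$ with $v=(x,y)$ and $x=(\hat x,x_d)\in\R^{d-1}\times\R$. In $V_i$ we use the \emph{height} $h=y-c_i$.

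Let $g$ be a smooth nondecreasing function that rises from $c_i$ to $c_{i+1}$ on $[c_i+2R,c_i+3R]$, $1\le i<k$, and is locally constant elsewhere. Let $\tilde g$ do the same on the intervals $[c_i+7R,c_i+8R]$. Let $\tau$ be a smooth function of $y$ with values in $[c_1-R,c_k+R]$ and $|\tau'|\le C/\lambda$. We require that, as a map of the height in each $V_i$, it has the following form.
\begin{itemize}
\item $\tau=-2$ on $[-R,-\lambda]\cup[2,R]$, and $\tau$ is nondecreasing on $[-R,0]$.
\item $\tau(h)=4h/\lambda$ on $H_0=[-\lambda/4,\lambda/2]$.
\item $\tau(h)=s_j(h-h_j)$ on $H_j=\{|s_j(h-h_j)|\le R/3\}$ for $j\ge1$. The points $h_j$ fill $[\frac15,\frac45]$ in steps of $4R\lambda$, and the slopes $s_j$ are alternately $4/\lambda$ and $1/(4\lambda)$.
\item $|\tau|\le R/3+1$ outside $[0.85,0.95]$. On this interval $\tau$ takes all $y$-values in $[c_1-3,c_k]$.
\end{itemize}
The intervals $H_j$, $j\ge0$, are called \emph{branches}.

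Let $I=[0.2,0.3]\subset\TT$. Among the $N$ intervals $\{(\nu+\vartheta)/N:|\vartheta|\le\frac12\}$, $\nu\in\mathbb Z$, choose distinct ones $I_\sigma\subset I$ for $\sigma\in\cA$. Choose a further one in $I$ and call its midpoint $\gamma$. On each of the $N$ intervals we use $\vartheta$ as coordinate.

\begin{definition}\label{def:model}
For $t\in[-5,5]^k$ let $F_t(\omega,x,y)=(N\omega,\bar x,\bar y)$, where
\begin{equation}\label{eq:form}
\bar x=e+(\alpha\hat x,\alpha_dx_d),\qquad \bar y=g(y)+\ell+\beta\,(y-g(y))+\varphi(x).
\end{equation}
In $V_i$ this means $\bar h=\ell+\beta h+\varphi(x)$. By default $e=(\cos2\pi\omega,\sin2\pi\omega,0,\dots,0)$, $\alpha=\alpha_d=\beta=\kappa$, $\ell=-2$ and $\varphi=0$. We make four smooth modifications.
\begin{enumerate}
\item[a)] On $I_\sigma$, for $\vartheta\in[0.19,0.31]$, let $\ell=\ell_\sigma$, let $e=e_\sigma$ be constant, and let
\[
\begin{array}{c|cccc}
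\sigma&\alpha&\alpha_d&\beta&\varphi(x)\\\hline
\sigma\in\{-1,1\}^d&\lambda&\lambda&3\lambda/2&-\frac34\lambda\,\sigma\cdot x\\
\sT,\ \sA&\kappa&\kappa&2\lambda&0\\
\sU&\kappa&\kappa&\lambda/2&0\\
\sB&\lambda&\kappa&\kappa&-\lambda|\hat x|^2
\end{array}
\]
The last coordinates of the $e_\sigma$ are fixed distinct numbers in $(0,1]$. Moreover $\hat e_\sB=0$, and $|\hat e_\sigma|=1$ for $\sigma\ne\sB$. Outside $\vartheta\in[0.1,0.4]$ we keep the default. In between, on the same schedule for all $\sigma$, we first raise the last coordinate of $e$, then move $\hat e$, and then interpolate the other coefficients.
\item[b)] Around $\gamma$, for $|\vartheta|\le0.01$, let $\beta=\lambda$ and $\ell=\chi_t(g(y))$. Here $\chi_t$ is smooth and linear in $t$, with $\chi_t(c_i)=t_i$ and $|\chi_t'|\le\frac12$. Thus $\bar h=t_i+\lambda h$ in $V_i$. We interpolate to the default at $|\vartheta|=0.05$.
\item[c)] Around $0$, for $|\vartheta|\le0.01$, replace the last two components by $\bar x_d=\kappa y$, $\bar y=\tau(y)-\kappa x_d$. As $|\vartheta|$ grows to $0.05$, first interpolate linearly from $\tau$ to $g-2$, and then linearly to the default.
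\item[d)] On a neighbourhood of $[\frac12,\frac12+\frac1N]$ replace $g$ by $\tilde g$, interpolating within distance $\frac1{2N}$.
\end{enumerate}
All this is done with $|\partial_\omega(\bar x,\bar y)|\le CN$ and $\|D_{v,t}(\bar x,\bar y)\|\le C/\lambda$.
\end{definition}

\begin{proposition}\label{prop:extend}
$F_t$ embeds $V$ into its interior. One can embed $V$ into any manifold of dimension $d+2$ in such a way that $(F_t)$ extends to a smooth family of diffeomorphisms.
\end{proposition}
\begin{proof}
The fibre maps \eqref{eq:form} are triangular with increasing diagonal terms. In c) the last two components are either of H\'enon type, or of the form $(\kappa(1-b)x_d+\kappa by,\ G(y)-\kappa bx_d)$ with $0\le b<1$ and $G'>0$. The derivative of the latter has positive definite symmetric part. So all fibre maps are orientation preserving embeddings. Over the $N$ preimages of a base point the centres $e$ are at least $1/(CN)$ apart. The images have $x$-diameter at most $C\kappa$, except for some of $x$-diameter at most $C\lambda$, whose centres are $1/C$ away from all others. Hence $F_t$ is injective.

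Circles are unknotted in $\R^{d+2}$. So there are two isotopy classes of orientation preserving embeddings $\iota:V\to\R^{d+2}$, and they differ by a twist in $\pi_1(SO(d+1))=\mathbb Z/2$. As $N$ is even, the class of $\iota\circ F_t$ does not depend on that of $\iota$. Choose $\iota$ in this class and apply the isotopy extension theorem with parameters. The resulting diffeomorphisms are supported in a ball.
\end{proof}

\subsection{Invariant leaves and unstable graphs}

\begin{hypothesis}\label{hyp}
$(f_t)_{t\in P}$, with $P=[-1,2]^k$, is a family of maps of $V$ that is sufficiently close to $(F_t)$ in $C^2(P\times V)$.
\end{hypothesis}

This is assumed from now on, and we often write $f$ for $f_t$. The maps $f_t$ need not be skew products. The symbol $o(1)$ denotes a quantity that tends to zero uniformly when $\kappa$ and the distance in Hypothesis~\ref{hyp} tend to zero, with $\lambda$ and $N$ fixed. We write $o(a)$ for $o(1)\,a$.

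\begin{proposition}[cf.\ \cite{HPS,IN}]\label{prop:leaves}
$V$ is the disjoint union of leaves $L_\theta=\{\omega=\Gamma_\theta(v,t)\}$, $\theta\in\TT$. They depend continuously on $\theta$ and $f$, satisfy $f(L_\theta)\subset L_{N\theta}$, and $\Gamma_\theta-\theta=o(1)$ in the $C^{1,1}$ norm. If $|\theta-\theta'|\le N^{-l}$, then $\|\Gamma_\theta-\Gamma_{\theta'}\|_{C^1}\le CN^{-l/3}$.
\end{proposition}
\begin{proof}
Taking preimages of such graphs contracts the $C^0$ distance by a factor $2/N$. It preserves a $C^{1,1}$ ball of radius $o(1)$, because $(C/\lambda)^2\ll N$. Its fixed point is $(\Gamma_\theta)$. In the universal cover, $L_\theta$ is the set of points whose orbits stay at bounded distance from $(N^n\theta)_n$, so the leaves partition $V$. Finally $\|\Gamma_\theta-\Gamma_{\theta'}\|_{C^0}\le2(2/N)^l$, and we interpolate with the $C^{1,1}$ bound.
\end{proof}

We use $v$ as coordinate on the leaves and say that the points of $L_\theta$ lie \emph{over} $\theta$. The map $\Phi_\theta=f|L_\theta$ is $o(1)$-close in $C^{1,1}$, jointly in $(v,t)$, to the fibre map of the model at $\omega=\theta$. Put
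\[
\Lambda=\bigcap_{n\ge0}f^n(V),\qquad\Lambda_i=\bigcap_{n\ge0}f^n(V_i).
\]
These compact sets depend upper semicontinuously on $f$. The map $\Phi_0$ has a sink $p_i\in V_i$ at height $-2+o(1)$. For $f$ it is a saddle with one unstable direction.

For a suitable constant $K\le C$, graphs $v=v(\omega)$ with Lipschitz constant $K$ are mapped to such graphs and are expanded by $N+o(1)$ in the $\omega$-direction. We call them \emph{unstable graphs}. In particular $\Lambda$ has a dominated splitting $E^{uu}\oplus E^{cs}$, where $E^{cs}$ is tangent to the leaves.

\begin{lemma}\label{lem:basic}
a) Every unstable graph over $[0,1]$ has a piece, lying over $[\frac12,\frac12+\frac1N]$ or over $[\frac12+\frac2N,\frac12+\frac3N]$, at whose points $\Phi_\theta$ has Lipschitz constant $o(1)$ on the ball of radius $1$. The image of this piece is a graph over $[0,1]$ at height $-2+o(1)$ in some $V_i$, and it meets $W^s(p_i)$.

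b) $\dim_H(\Lambda\cap L_\theta)\le3/2$ for all $\theta$.
\end{lemma}
\begin{proof}
a) Over $[\frac12,\frac12+\frac3N]$ the coordinate $y$ varies by less than $1$. So it stays at distance at least $R$ from the intervals where $\tilde g$ rises, or from those where $g$ rises.

b) If $\theta'$ lies in some $I_\sigma$, then $\Phi_{\theta'}$ maps a ball of radius $\rho$ into $C/\lambda$ balls of radius $\lambda\rho$. Otherwise it maps it into $C/(\lambda\epsilon)$ balls of radius $\epsilon\rho$, where $\epsilon=o(1)$. Sum over the $N$ preimages $\theta'$ of a point. The sum of the $3/2$-th powers of the radii is multiplied by at most $C\lambda^{1/2}+o(1)<\frac12$. Now iterate.
\end{proof}

\section{Intermingled basins in families of diffeomorphisms}

\subsection{Intermingled basins}

The basin $\cB(\mu)$ of an invariant probability measure is the set of points whose empirical measures converge to $\mu$. The measure is \emph{physical} if its basin has positive volume.

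\begin{definition}\label{def:inter}
A diffeomorphism $f$ has \emph{$k$ intermingled attractors} in a trapping region $V$ if the following holds.
\begin{enumerate}
\item[a)] It has exactly $k$ physical measures $\mu_1,\dots,\mu_k$ in $V$. They are ergodic hyperbolic SRB measures with a positive exponent and with disjoint supports, and their basins cover almost all of $V$.
\item[b)] Every nonempty open subset of $V$ meets each $\cB(\mu_i)$ in a set of positive volume.
\end{enumerate}
If a) holds with $k=2$ and b) holds for $i=2$, we say that $\mu_1$ has a \emph{riddled basin}.
\end{definition}

\begin{proposition}\label{prop:criterion}
Assume Hypothesis~\ref{hyp} and suppose that $W^u(p_i)\subset V_i$ for all $i$. Then Definition~\ref{def:inter}a) holds, and every open set that meets $W^s(p_i)$ meets $\cB(\mu_i)$ in positive volume.
\end{proposition}

This is a local version of \cite[Theorem A]{DVY}; a proof is given in Section~\ref{sec:erg}. Our task is therefore to make all the stable manifolds $W^s(p_i)$ dense while each unstable manifold stays in its own region.

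\subsection{One-parameter families}

Let $M$ be a closed manifold of dimension at least $5$, and let $r\in\{2,3,\dots,\infty\}$. A $C^r$ family is a $C^r$ map $(t,z)\mapsto f_t(z)$, with $t$ in a compact interval or cube, such that each $f_t$ is a diffeomorphism of $M$. With the $C^r$ topology these families form a Baire space.

\begin{theorem}\label{thm:one}
For every $k\ge2$ there are a nonempty open set $\cU$ of one-parameter $C^r$ families on $M$ and a residual subset $\mathcal R\subset\cU$ with the following property. Each family in $\mathcal R$ has a Cantor set of parameters at which it has $k$ intermingled attractors.
\end{theorem}

\subsection{The dimension of the parameter set}

The next two theorems hold for all families in an open set.

\begin{theorem}\label{thm:dim}
For every $k\ge2$ and $\varepsilon>0$ there is a nonempty open set of $k$-parameter $C^r$ families on $M$ in each of which the parameters with $k$ intermingled attractors contain a compact set of Hausdorff dimension greater than $k-\varepsilon$.
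\end{theorem}

\begin{theorem}\label{thm:riddled}
For every $\varepsilon>0$ there is a nonempty open set of one-parameter $C^r$ families on $M$ in each of which the parameters with a riddled basin have Hausdorff dimension greater than $1-\varepsilon$.
\end{theorem}

\begin{remark}
a) Let $\varepsilon<1$. By the slicing theorem \cite[Chapter 10]{Mat}, a set of lines of positive measure meets the parameter set of Theorem~\ref{thm:dim} in dimension greater than $1-\varepsilon$. So one-parameter families meet intermingled basins with positive probability, and not only in the sense of category.

b) In \cite{Kan,Keller} the basins are riddled because the attractor carries a measure with positive normal exponent, and the invariant submanifold keeps the attractor itself from escaping. Here the horseshoe over $\theta=0$ provides the expansion, and the choice of the parameter prevents the escape.

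c) We do not obtain an open set of diffeomorphisms with intermingled basins. Whether one exists on a closed manifold is not decided here, and neither are the dimensions $3$ and $4$.
\end{remark}

\section{Proofs}

\subsection{Distortion estimates}

A \emph{chord} is the difference $(\Delta x,\Delta h)$ of two points of $V_i$ in the same leaf. It is \emph{steep} if $|\Delta h|>4|\Delta x|_1$. The model is affine on $V_i$ in the following three kinds of steps:
\begin{enumerate}
\item[(i)] $\theta\in I_\sigma$ with $\sigma\neq\sB$, and $N\theta\in I$;
\item[(ii)] $\theta=\gamma$;
\item[(iii)] $\theta=0$, and $h$ lies in a branch $H_j$.
\end{enumerate}
We consider orbit segments made of such steps, in this order. The \emph{itinerary} of a segment is its list of base points $\theta$ and branches. Its \emph{expansion} $D$ is the $h$-component of the image of the vector $(0,1)$ under the derivative along the leaves.

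\begin{lemma}\label{lem:dist}
Let a segment of length $l$ for $f_t$ have expansion $D$, and let $l\,|t-t'|\le C$.
\begin{enumerate}
\item[a)] Every segment for $f_{t'}$ with the same itinerary has expansion $(1+o(1))D$.
\item[b)] If the initial chord between two such segments is steep, it stays steep, and in the end $\Delta h$ has been multiplied by a factor in $[D/3,3D]$.
\item[c)] Under concatenation of two segments the expansions multiply, up to a factor $1+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\sigma\in\{-1,1\}^d$ the model maps $(\Delta x,\Delta h)$ to $\lambda(\Delta x,\frac32(\Delta h-\frac12\sigma\cdot\Delta x))$. In the other steps the new $\Delta x$ is $o(1)$ times the old chord. So steepness and the sign of $\Delta h$ are preserved, and the images of $(0,1)$ make an angle $o(1)$ with $(0,1)$.

Pull $dh$ back along the first segment. This gives covectors $D_\nu(dh-p_\nu\cdot dx)$ with $D_0=D$. They satisfy $p_\nu=\frac12\sigma+\frac23p_{\nu+1}+o(1)$ or $p_\nu=o(1)$, so $|p_\nu|_\infty\le2$. Steps (i) and (ii) contract, while steps (iii) contract $x$ and expand $h$. Hence segments with the same itinerary are, at time $\nu$, within $\delta_\nu=C(2^{-\nu}+2^{\nu-l}+|t-t'|)$ of each other. The linear parts of the model do not depend on $t$. So a chord is transported by a matrix that differs by $o(\delta_\nu)$ from the derivative along the first segment. The value of the covector on a steep chord therefore changes by a factor $1+o(\delta_\nu)$ in each step. Since $\sum\delta_\nu\le C$, the final height difference is
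\[
(1+o(1))\,D\,(\Delta h-p_0\cdot\Delta x).
\]
The same holds for tangent vectors, and all three claims follow.
\end{proof}

\subsection{Keeping the attractors apart}

Fix $i$. A point of $L_0\cap V_i$ is \emph{tame} if its forward orbit stays in $V_i\cap\{|h|<R/2\}$. It is \emph{safe} if in addition it converges to $p_i$. Safety is an open condition.

For each sequence $j=j_1j_2\dots$ of branches, the backward graph transform shows that the points visiting $H_{j_1},H_{j_2},\dots$ in turn form a graph $h=\zeta_j(x,t)$ with Lipschitz constant $o(1)$. These points are tame. We write $\zeta$ for $\zeta_{00\dots}=o(1)$. All points strictly below $\zeta$ with $h>-R/2$ are safe, and so are all points with $2\le h<R/2$.

A \emph{past} is a sequence $w=w_1w_2\dots$ in $\cA\setminus\{\sB\}$. Let $\theta_0=\gamma$, and let $\theta_n$ be the preimage of $\theta_{n-1}$ in $I_{w_n}$. By contraction there is a unique backward orbit $a_{-n}\in L_{\theta_n}\cap V_i$, $n\ge0$. It is Lipschitz in $t$ with constant $o(1)$. Put $z_m=f^{m+1}(a_0)\in L_0$. We say that $w$ \emph{follows} $j_1\dots j_m$ if
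\[
h(z_{l-1})\in H_{j_l}\quad(1\le l\le m)\qquad\text{and}\qquad h(z_m)\in[-\tfrac12,1].
\]
It then follows each initial part of this word as well. The expansion from $a_{-n}$ to $z_m$ is denoted by $D_{n,m}$.

We say that \emph{depth $n$ is safe} if $f^{n+1}(v)$ is safe for every $v\in\Lambda_i\cap L_{\theta_n}$ whose preimage does not lie over $\theta_{n+1}$. This involves only $w_1\dots w_{n+1}$. By compactness and upper semicontinuity it is an open condition on $f$.

\begin{lemma}\label{lem:noleak}
If all points of $f(\Lambda_i\cap L_\gamma)$ are tame, then $W^u(p_i)\subset V_i$. This applies if some past follows an infinite sequence of branches and all its depths are safe.
\end{lemma}
\begin{proof}
The second claim holds because each point of $\Lambda_i\cap L_\gamma$ other than $a_0$ leaves the sequence $(\theta_n)$ at some depth.

For the first claim, parametrize $W^u(p_i)$ by $W(\theta)\in L_\theta$, $\theta\in\R$, with $W(0)=p_i$ and $f(W(\theta))=W(N\theta)$. Suppose that $|h(W(\theta))|\ge R$, with $|\theta|$ minimal. Away from modification c), $f$ maps $V_i$ into $\{|h|\le R_0+1\}$. So $\theta/N$ is within $1/(10N)$ of an integer $\nu$.

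The point $W(\nu)$ is tame. This is clear if $\nu=0$. Otherwise write $\nu=N^q\nu'$ with $N\nmid\nu'$. By minimality, $W(\nu'/N)\in\Lambda_i$. If this point lies over $\gamma$, its image is tame by assumption. If not, its image has height $-2+o(1)$ and is safe.

Hence $|\tau(h(W(\nu)))|\le R/2+o(1)$. The heights of $W(\theta/N)$ and $W(\nu)$ differ by at most $K/N$, and $|\tau'|\le C/\lambda\ll N$. Since $h(W(\theta))$ is, up to $o(1)$, a convex combination of $-2$ and $\tau(h(W(\theta/N)))$, its modulus is at most $R/2+1$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:ordinary}
Let $w$ follow $j_1\dots j_m$, with $j_m\ne0$ and $D_{n,m}\in[\frac1{40},40]$. Then every $v\in L_{\theta_n}$ with $|h(v)|\le R_0+1$ has the same itinerary as the segment from $a_{-n}$ to $z_m$. If $|h(v)-h(a_{-n})|\ge L/2$, then $f^{n+1}(v)$ is safe. In particular, depth $n$ is safe if $w_{n+1}\ne\sA$.
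\end{lemma}
\begin{proof}
Join $a_{-n}$ to the point $(x,h)=(0,2R_0)$, and this point to $v$, by two steep line segments. Move along this path. As long as the itinerary does not change, Lemma~\ref{lem:dist} shows that the final height differs from $h(z_m)$ by at most $240(3R_0+1)<R/4$. The earlier heights in $L_0$ differ from those of the $z_l$ by at most $C\lambda$. Endpoints of branches are mapped to heights near $\pm R/3$, or near $-1$ and $2$ in the case of $H_0$. So no endpoint is reached, and the itinerary never changes.

If $|h(v)-h(a_{-n})|\ge L/2$, the chord is steep, and its final height difference is at least $L/240>4$ in modulus. So the final point lies in $\{3\le|h|\le R/3\}$ and is safe.

Finally, $\theta_n\in I$. So a point of $\Lambda_i\cap L_{\theta_n}$ has height $\ell_\sigma+O(\lambda)$ if its preimage lies over $I_\sigma$, and height $-2+o(1)$ otherwise. This gives the last claim.
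\end{proof}

\subsection{Letting open sets escape}

The letters $\sA$ and $\sB$ have the same level. We use this to distinguish an arbitrary open set from $\Lambda_i$. Say that $\theta$ \emph{begins with} $\sigma_1\dots\sigma_l$ if $N^{\nu-1}\theta\in I_{\sigma_\nu}$ for $1\le\nu\le l$ and $N^l\theta\in I$.

\begin{lemma}\label{lem:word}
Let $O\subset\operatorname{int}V$ be open and nonempty, and let $t^0\in P$. There are an index $i$, a word $\sigma_1\dots\sigma_q$ over $\{-1,1\}^d$ and $\delta>0$ such that the following holds for all $t$ near $t^0$. The set $O$ meets $W^s(p_i)$. If $\theta$ begins with $\sigma_1\dots\sigma_q$, and if the first $q+1$ preimages of $a\in\Lambda_i\cap L_\theta$ lie over $I_\sA,I_\sT,\dots,I_\sT$, then:
\begin{enumerate}
\item[a)] for each $v\in\Lambda_i\cap L_\theta$ with preimage over $I_\sB$, the chord $f^qv-f^qa$ is steep and has $\Delta h\le-\delta$;
\item[b)] a forward iterate of $O$ contains an arc in $L_\theta\cap V_i\cap\{|h|\le R_0\}$ with endpoints $v_\pm$ such that the chords $f^qv_\pm-f^qa$ are steep and have $\pm\Delta h\ge\delta$.
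\end{enumerate}
\end{lemma}
\begin{proof}
We work at $t^0$ until the end of the proof. Let $\theta_\sB\in I_\sB$ be the fixed point of $\theta\mapsto N\theta$. An iterate of $O$ contains an unstable graph over $[0,1]$. By Lemma~\ref{lem:basic}a) there is $i$ such that $O$ meets $W^s(p_i)$ and an iterate $O'$ of $O$ meets $L_{\theta_\sB}\cap\operatorname{int}V_i$.

\emph{Step 1: pressing onto a paraboloid.} Consider an orbit in $V_i$ that makes steps with the letter $\sB$. Start with the plane $\{x_d=0,\ h=0\}$ as tangent plane $E$, and carry it along by the derivative. It remains a graph over the $\hat x$-space with slope at most $5$. For a chord from the orbit to another point put $\rho=|\Delta\hat x|$. Subtract from the chord the vector of $E$ with the same $\hat x$-part, and let $\eta\in\R^2$ be the $(x_d,h)$-part of what remains. By Taylor's formula one step gives
\begin{equation}\label{eq:taylor}
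\bar\rho=\lambda\rho+o(\rho+|\eta|),\qquad\bar\eta=(0,-\lambda\rho^2)+o(|\eta|+\rho^2).
\end{equation}
Call the chord \emph{flat} if $|\eta|<4\rho^2/\lambda$. Since $\rho\le4$, \eqref{eq:taylor} has three consequences.
\begin{itemize}
\item A flat chord stays flat, and its image has $\bar\eta=\lambda\rho^2\big((0,-1)+o(1)\big)$.
\item The inequality $|\eta|<10\rho$ is preserved. It implies $\bar\rho\ge\lambda\rho/2$ and $|\bar\eta|/\bar\rho^2\le2/\lambda+o(|\eta|/\rho^2)$. So such a chord becomes flat.
\item If this inequality never holds, then $|\bar\eta|\le(\lambda|\eta|/100+o(1))|\eta|$ in each step. So after $\nu$ steps the chord has length at most $C_\lambda\lambda^{100\nu}$.
\end{itemize}
Here $C_\lambda$ denotes constants that may also depend on $\lambda$.

Take a disc of dimension $d-1\ge2$ in $O'\cap L_{\theta_\sB}\cap V_i$, parallel to the $\hat x$-space. Call a point $u$ of the disc bad if, for some $v\in\Lambda_i\cap L_{\theta_\sB}$, the chord from $u$ to $v$ never becomes flat under iteration of $\Phi_{\theta_\sB}$. For two such pairs $(u,v)$ and $(u',v')$ we get
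\[
(\lambda/2)^\nu|u-u'|\le|v-v'|+2C_\lambda\lambda^{100\nu}\qquad(\nu\ge0).
\]
Optimizing over $\nu$ gives $|u-u'|\le C_\lambda|v-v'|^{0.9}$. By Lemma~\ref{lem:basic}b) the bad points have dimension at most $5/3$. Fix a point $u$ that is not bad. By compactness, all chords from $u$ to $\Lambda_i\cap L_{\theta_\sB}$ are flat after a fixed number $n_0$ of steps. The same is true over base points near $\theta_\sB$.

Fix a large $n_1\ge n_0+2$. For $\theta\in I$ pull $\theta$ back $n_1$ times through $I_\sB$. Over this preimage take the point with coordinate $u$; it lies in $O'$. Let $z(\theta)\in L_\theta$ be its image under $f^{n_1}$, and let $E(\theta)$ be the plane carried along. We claim that for every $v\in\Lambda_i\cap L_\theta$ with preimage over $I_\sB$, the chord $v-z(\theta)$ is the image of a flat chord. If $n_1$ successive preimages of $v$ lie over $I_\sB$, this is the choice of $u$. Otherwise go back to the last leaf that contains preimages of both $v$ and $z(\theta)$. There the first has $|\hat x|=1+O(\lambda)$ and the second has $|\hat x|=O(\lambda)$, so their chord is flat. Consequently
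\begin{equation}\label{eq:parab}
v-z(\theta)\ \text{ has }\ \rho>0\ \text{ and }\ \eta=\lambda^{-1}\rho^2\big((0,-1)+o(1)\big).
\end{equation}

\emph{Step 2: steering.} For $\theta\in I$ let $a(\theta)\in\Lambda_i\cap L_\theta$ be the point with preimages over $I_\sA,I_\sT,I_\sT,\dots$. Recall that $\ell_\sA=\ell_\sB$, that $\hat e_\sB=0$, and that $e_\sA$ and $e_\sB$ have different last coordinates. Hence $z(\theta)-a(\theta)$ and $E(\theta)$ span a hyperplane $\{dh=p_0\cdot dx\}$ with $p_0=O(\lambda)$.

Suppose that $\theta$ begins with a word $\sigma_1\dots\sigma_l$ over $\{-1,1\}^d$. For $\nu\le l$ consider the chord $b_\nu=f^\nu z(\theta)-f^\nu a(\theta)$ and the images of the basis of $E(\theta)$ that lies over the standard basis of the $\hat x$-space. Let $A_\nu$ be the $d\times d$ matrix of the $x$-parts of these vectors, and let $p_\nu$ be the slope of their span. The chord $b_{\nu+1}$ differs by $o(|b_\nu|^2)$ from the image of $b_\nu$ under the derivative at $f^\nu z(\theta)$. So, as long as $|p_\nu|_\infty\le1$, induction gives $\|A_\nu\|\le C(1.1\lambda)^\nu$, $\|A_\nu^{-1}\|\le C(0.9\lambda)^{-\nu}$ and
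\begin{equation}\label{eq:slopes}
p_{\nu+1}=\Pi_\nu(p_\nu)+o\big((2\lambda)^\nu\big),\qquad\Pi_\nu(p)=\tfrac32\big(p-\tfrac12\sigma_{\nu+1}\big)+o(1).
\end{equation}
Here $\Pi_\nu$ is the action of that derivative on slopes. Its Lipschitz constant is less than $2$.

Assume that $|p_\nu|_\infty\le1$ for all $\nu\le l$ and all $\theta$ beginning with $\sigma_1\dots\sigma_l$. Then $p_l$ varies by $o(1)$ among these $\theta$. Indeed, in these steps the model does not depend on $\theta$. So by Proposition~\ref{prop:leaves} the maps used at time $\nu$ vary by $o(N^{-(l-\nu)/3})$ in $C^1$, also for negative $\nu$. By contraction the same bound holds for the points and for $\Pi_\nu$, and with $\nu=0$ for $E(\theta)$. At time $\lfloor l/2\rfloor$ the slope therefore varies by at most $o(C_\lambda^lN^{-l/6})=o(4^{-l})$. At later times $\nu$ the errors in \eqref{eq:slopes} are $o(N^{-(l-\nu)/3})+o((2\lambda)^\nu)$. An error made at time $\nu$ is amplified by at most $2^{l-\nu}$, so the total is $o(1)$.

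Let $\sigma_{l+1}$ be the vector of signs of $p_l$ at one of these $\theta$. Then \eqref{eq:slopes} gives $|p_{l+1}|_\infty\le\frac34+o(1)$ for all $\theta$ beginning with $\sigma_1\dots\sigma_{l+1}$. By induction we obtain an infinite word and a point $\theta^*$ with $|p_\nu|_\infty\le1$ for all $\nu$.

\emph{Step 3: the separating leaf.} Write $a^*=a(\theta^*)$ and $z^*=z(\theta^*)$. The backward graph transform along the orbit of $a^*$ gives invariant graphs $h=\psi_\nu(x)$ through the points $f^\nu a^*$, with $|D\psi_\nu|_\infty\le2$ and $\operatorname{Lip}(D\psi_\nu)=o(1)$. The quantity $h-\psi_\nu(x)$ is multiplied by $\frac32\lambda+o(1)$ in each step. A chord that never becomes steep has length $O((1.1\lambda)^\nu)$. Hence the chord from $a^*$ to a point off the graph of $\psi_0$ becomes steep, and its $\Delta h$ then has the sign of $h-\psi_0(x)$. The same applies to vectors that are not tangent to the graph.

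By Step 2, $z^*$ lies on the graph of $\psi_0$, and $E(\theta^*)$ is tangent to it. For $v$ as in \eqref{eq:parab} we conclude that
\[
h(v)-\psi_0(x(v))=-\lambda^{-1}\rho^2(1+o(1))<0.
\]
These points $v$ form a compact set. So after a fixed number of steps all their chords from $a^*$ are steep with $\Delta h<0$. A short segment through $z^*$ in the $h$-direction lies in an iterate of $O$, and the chords to its endpoints become steep with opposite signs. These are open conditions. If $q$ is large and $t$ is near $t^0$, then $(\theta,a)$ is so close to $(\theta^*,a^*)$ that they still hold. They persist up to time $q$ by Lemma~\ref{lem:dist}, with a uniform lower bound $\delta$.
\end{proof}

\begin{lemma}\label{lem:test}
In the situation of Lemma~\ref{lem:word} there is $q'\ge q$ with the following property. Let $t$ be near $t^0$, and let a past $w$ in $V_i$ follow $j_1\dots j_{m'}$. Suppose that $n'-n\ge q'$, $m'-m\ge q'$, $D_{n,m},D_{n',m'}\in[\frac1{40},40]$ and
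\begin{gather*}
w_nw_{n-1}\dots w_{n-q+1}=\sigma_1\dots\sigma_q,\qquad w_{n+1}=\sA,\qquad w_{n+2}=\dots=w_{n'+1}=\sT,\\
j_m\ne0,\qquad j_{m+1}=\dots=j_{m'}=0.
\end{gather*}
Then the depths $n,\dots,n'$ are safe, and $O$ meets all of $W^s(p_1),\dots,W^s(p_k)$.
\end{lemma}
\begin{proof}
At depth $n$, Lemma~\ref{lem:ordinary} covers all points except those with preimage over $I_\sB$. Let $v$ be one of these, or one of the points to be checked at a depth $n''\in(n,n']$. By Lemma~\ref{lem:ordinary} its orbit shares the itinerary of $a_{-n}$ up to $z_m$. Its chord from that orbit becomes steep with $\Delta h<0$. In the first case this is Lemma~\ref{lem:word}a), and $\Delta h\le-\delta/120$ at $z_m$, because $D_{n-q,m}\ge D_{n,m}$. In the second case it holds from the start, because $\ell_\sT$ is the largest level.

Suppose that the orbit of $v$ is not strictly below $\zeta$ at any of the times of $z_m,\dots,z_{m'}$. Then it stays between $\zeta$ and the points $z_l$, so it uses the branch $H_0$ throughout. At $z_{m'}$ its chord has $|\Delta h|\ge(3/\lambda)^{q'}\delta/120$ in the first case, and $|\Delta h|\ge D_{n'',m'}L/6\ge L/240$ in the second. For large $q'$ both numbers exceed $2$. This is impossible, as $h(z_{m'})\le1$. So the orbit gets below $\zeta$ and is safe.

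The point $z_m$ is within $(C\lambda)^{q'}$ of $\zeta$. The corresponding images of $v_\pm$ have steep chords from $z_m$ with $\pm\Delta h\ge\delta/120$. For large $q'$ they lie on different sides of $\zeta$. So an iterate of $O$ contains an arc in $L_0$ that crosses $\zeta$. A later iterate contains an arc from $\zeta$ to height $1$. The image of this arc takes all the $y$-values $c_l-2$, $1\le l\le k$, and therefore meets each $W^s(p_l)$.
\end{proof}

\subsection{Coding the parameters}\label{sec:codes}

A \emph{code} $c$ consists of a past $w^i$ and an infinite sequence $j^i$ of branches for each $i=1,\dots,k$.

\begin{lemma}\label{lem:param}
There is a unique $t(c)\in P$ at which each $w^i$ follows $j^i$ in $V_i$, and $t(c)\in[-\frac12,1]^k$. If all sequences of $c$ and $c'$ agree in their first $m$ entries, then $|t(c)-t(c')|\le C(C\lambda)^m$.
\end{lemma}
\begin{proof}
The conditions are $h(z_0)=\zeta_{j^i}(x(z_0),t)$ in $V_i$. By Definition~\ref{def:model}b) they have the form $t_i=\Psi_i(t)$, where $\Psi_i$ has values in $[-\frac12,1]$ and Lipschitz constant $o(1)$. A change of the code after $m$ entries changes $\Psi_i$ by at most $C(C\lambda)^m$.
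\end{proof}

We build codes from \emph{finite codes}, whose components have the form $(w_1\dots w_{n+1},\ j_1\dots j_m)$ with $n=n_i$ and $m=m_i$. The lengths of the $2k$ words will always be comparable. By Lemmas~\ref{lem:dist} and~\ref{lem:param} the finite code then determines $D_{n,m}$ up to a factor $1+o(1)$, whichever extension $c$ and parameter $t(c)$ we use. The finite code is \emph{balanced} if all $D_{n_i,m_i}$ lie in $(\frac1{20},20)$. For small $\lambda$ this forces $(n_i+1)/m_i$ to be close to $1$.

We start with $n=0$, $m=1$, $w_1=\sT$ and $j_1\ne0$ in every component. This code is balanced. There are two ways to extend a component of a balanced code.

\emph{An ordinary step.} Append any letter $w_{n+2}\ne\sB$. Append any branch $j_{m+1}\ne0$ of slope $4/\lambda$ if $D_{n,m}\le1$, and of slope $1/(4\lambda)$ otherwise. The coefficient $\beta$ of $w_{n+1}$ lies in $[\lambda/2,2\lambda]$, so $D_{n+1,m+1}\in(\frac1{12},12)$. There are at least $1/(20R\lambda)$ choices for the branch. Unless $w_{n+2}=\sA$, the new depth is safe by Lemma~\ref{lem:ordinary}.

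\emph{A test of $O$.} Suppose that all extensions of the code have parameters in the neighbourhood of $t^0$ given by Lemma~\ref{lem:word}. In component $i$ make ordinary steps with the letters $\sigma_q,\dots,\sigma_1,\sA$. Append $q'$ branches $0$ and $q'$ letters $\sT$. Append further letters $\sT$ until $D<\frac1{10}$ for the first time. Then append pairs $(\sT,0)$, each of which multiplies $D$ by $8+o(1)$, until $D\ge\frac1{10}$. The code is balanced again. By Lemma~\ref{lem:test} all new depths are safe, and $O$ meets every $W^s(p_l)$.

The length of a test is bounded in terms of $q$, $q'$ and $\lambda$. We make a test only when the code is already much longer than this bound, and we use the letter $\sA$ only in tests.

Let $O_1,O_2,\dots$ be a countable base of nonempty open sets of $\operatorname{int}V$.

\subsection{Proof of Theorem~\ref{thm:one}}

Embed $V$ into $M$ by Proposition~\ref{prop:extend}. Let $\one=(1,\dots,1)$, and let $u\in[-2,2]^k$ with $u_1=0$; it is chosen in Step 2. We consider families $G=(G_s)_{s\in[-1,2]}$ that are $C^2$-close on $V$ to $(F_{u+s\one})$. Then
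\begin{equation}\label{eq:unfold}
f_t:=G_{t_1}+F_t-F_{u+t_1\one}
\end{equation}
satisfies Hypothesis~\ref{hyp}, and $f_{u+s\one}=G_s$.

Given a finite code, complete its pasts by $\sT\sT\dots$. In component $i$ let $Y_i=h(z_{m_i})$. Let $S_i$ be the expansion from $z_0$ to $z_{m_i}$, and let $Q_i$ be the expansion from $a_{-n_i-1}$ to $z_0$. For a balanced code, $S_iQ_i/\lambda\in[1/C,C]$. We call the code \emph{staggered} if
\[
Q_i\,\lambda^{-\nu_i/k}\in(\tfrac13,3)\qquad(1\le i\le k),
\]
where $\nu_1,\dots,\nu_k$ are consecutive integers in some order. Appending $\sT$ or $\sU$ multiplies $Q_i$ by $(2+o(1))\lambda$ or by $(\frac12+o(1))\lambda$. So one of these two letters preserves the condition, with $\nu_i+k$ in place of $\nu_i$. For the same reason every balanced code can be made staggered by ordinary steps with these letters. The number of steps needed is bounded in terms of $\lambda$ and the ratios $Q_i/Q_l$.

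The height of $z_0$ moves with speed $1+o(1)$ in $s$. Its $x$-coordinate and the map $\Phi_0$ move with speed $o(1)$. As long as the branches stay the same, the proof of Lemma~\ref{lem:dist} therefore gives
\begin{equation}\label{eq:speed}
Y_i(s')-Y_i(s)=(1+o(1))\,S_i\,(s'-s).
\end{equation}

Let $c$ be a finite code, and let $J$ be a closed interval with rational endpoints such that $u+J\one\subset\operatorname{int}P$. We call $(J,c)$ \emph{good} for $G$ if for all $s\in J$ and all $i$:
\begin{itemize}
\item the $i$-th past follows the $i$-th word of branches, and $Y_i\in(\frac14,\frac34)$;
\item the depths $0,\dots,n_i$ are safe;
\item the inequalities defining balanced and staggered codes hold, and $|J|\max_lS_l>\frac1{10}$.
\end{itemize}
The families for which $(J,c)$ is good form an open set $\cU(J,c)$.

\emph{Step 1: a good pair can be refined without changing the family.} Take the component $i$ with the smallest $\nu_i$. Then $S_i\ge C^{-1}\lambda^{1-1/k}\max_lS_l$. By \eqref{eq:speed} the interval $Y_i(J)$ has length at least $C^{-1}\lambda^{1-1/k}$, which is much larger than the spacing $4R\lambda$ of the branches. Append the letter $\sT$ or $\sU$ that keeps the code staggered. This moves $z_{m_i}$ by at most $C\lambda$. So, as $s$ runs through $J$, this point still crosses many branches of each slope. Append one of these branches with the slope required for an ordinary step.

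Let $J'$ be the interval on which this branch is used and the new $Y_i$ lies in $[\frac13,\frac23]$, with endpoints slightly adjusted to be rational. The new $S_i$ is the largest of all $S_l$, and $|J'|S_i$ is close to $\frac13$. The new depth is safe by Lemma~\ref{lem:ordinary}. The other components are unchanged. So the new pair is good. There are at least two disjoint choices of $J'$ in the interior of $J$.

\emph{Step 2: a good pair exists.} Take a balanced and staggered code $c$ built as in Section~\ref{sec:codes}. Extend it to a code $\tilde c$ by completing each past with $\sT\sT\dots$ and continuing each word of branches with a branch within $C\lambda$ of $\frac12$. At $t'=t(\tilde c)$ we have $Y_i=\frac12+O(\lambda)$ for all $i$. Put $u'=t'-t_1'\one$, and take an interval $J$ of length about $1/(5\max_lS_l)$ around $t_1'$. By \eqref{eq:speed} and Lemmas~\ref{lem:ordinary} and~\ref{lem:test}, $(J,c)$ is good for the family $(f_{u'+s\one})$.

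Apply this to the model $(F_t)$ and a code built from ordinary steps. We define $u$ to be the resulting $u'$. This gives a pair $(J_0,c_0)$ for which $\cU:=\cU(J_0,c_0)$ is nonempty.

\emph{Step 3: a test needs only a small perturbation.} Let $\cU(J,c,\nu)$ be the set of $G\in\cU(J,c)$ that have a good pair $(J',c')$ such that $J'\subset J$, $c'$ extends $c$, and $O_\nu$ meets all $W^s(p_l)$ for all $s\in J'$. This set is open. We show that it is dense in $\cU(J,c)$.

Given $G\in\cU(J,c)$, repeat Step 1 forever. We obtain a code $c_*$ and a point $s_*\in\operatorname{int}J$ with $t(c_*)=u+s_*\one$. Apply Lemma~\ref{lem:word} to $O_\nu$ and $t^0=t(c_*)$. Now stop the repetition after a very large number of steps, make the test of $O_\nu$, and make the code staggered again. Call the result $c'$.

Step 2, applied to $c'$ and the family \eqref{eq:unfold}, gives $u'$ and $J'$. By Lemma~\ref{lem:param}, $u'-u$ is as small as we wish, and $J'$ is as close to $s_*$ as we wish. On $V$ the family $(f_{u'+s\one})$ differs from $G$ by $F_{u'+s\one}-F_{u+s\one}$, which is small in $C^\infty$. With a cut-off function it extends to a family $G'$ on $M$ close to $G$. The depths belonging to $c$ are safe on $J'$ because $G'\in\cU(J,c)$. The later ones are safe by construction. Hence $G'\in\cU(J,c,\nu)$.

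\emph{Step 4.} Let $\mathcal R$ be the complement in $\cU$ of the countably many nowhere dense sets $\cU(J,c)\setminus\cU(J,c,\nu)$. Let $G\in\mathcal R$. Starting from $(J_0,c_0)$, alternate two operations: pass to a good pair as in Step 3 for the next $O_\nu$, and split into two disjoint intervals by Step 1. This defines a Cantor set of parameters. At each of them, every $V_i$ has a past that follows an infinite sequence of branches and has only safe depths. Moreover, all $W^s(p_l)$ are dense in $V$. Lemma~\ref{lem:noleak} and Proposition~\ref{prop:criterion} complete the proof.\qed

\subsection{Proof of Theorems~\ref{thm:dim} and~\ref{thm:riddled}}

Let $(f_t)$ be any family satisfying Hypothesis~\ref{hyp}. We construct a tree of balanced codes in which all $m_i$ have a common value $m$. A \emph{free step} is an ordinary step with the letter $\sT$ in every component, with all choices of branches allowed.

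For each $\nu$, cover $P$ by finitely many of the neighbourhoods that Lemma~\ref{lem:word} provides for $O_\nu$. By Lemma~\ref{lem:param}, every sufficiently long code admits a test of $O_\nu$, and the lengths of these tests are bounded. We make this test at one fixed value of $m$, with fixed choices, and let the other components catch up by fixed ordinary steps. All remaining steps are free. We choose the values of $m$ for the tests so sparse that the proportion of free steps tends to $1$.

The infinite paths of the tree are codes. Their parameters form a compact set $Z$. By Lemma~\ref{lem:noleak} and Proposition~\ref{prop:criterion}, $f_t$ has $k$ intermingled attractors for each $t\in Z$.

Suppose that two paths $c,c'$ separate at a free step from $m$ to $m+1$, and that they choose different branches in component $i$. The two points $z_m$ are then at least $R\lambda$ apart. The pasts agree up to $w_{n_i+2}$. So at a common parameter the two points would differ by at most $CD_{n_i+2,m}\le C\lambda^2$. Since $z_m$ is Lipschitz in $t$ with constant $(C/\lambda)^m$, we get
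\[
|t(c)-t(c')|\ge(\lambda/C)^{m+1}.
\]
Give equal weights to the choices in each free step. For the resulting measure on $Z$, a set of diameter less than $(\lambda/C)^m$ has mass at most $(20R\lambda)^{km'}$. Here $m'$ counts the free steps up to level $m$, so $m'/m\to1$. The mass distribution principle yields
\[
\dim_HZ\ge k\,\frac{\log(20R\lambda)}{\log(\lambda/C)}.
\]
This exceeds $k-\varepsilon$ if $\lambda$ was chosen small enough, and Theorem~\ref{thm:dim} follows.

For Theorem~\ref{thm:riddled} take $k=2$ and any family $(G_s)$ close to $(F_{(s,-1)})$. Put $f_t=G_{t_1}+F_t-F_{(t_1,-1)}$ and keep $t_2=-1$. Then $f(\Lambda_2\cap L_\gamma)$ lies at height $-1+O(\lambda)$ and is safe. Repeat the construction with the first component only, solving only for $t_1$ in Lemma~\ref{lem:param}. If Lemma~\ref{lem:word} returns the index $2$, then $O_\nu$ already meets $W^s(p_2)$, and we omit the test. For a set of $s$ of dimension greater than $1-\varepsilon$ we obtain $W^u(p_i)\subset V_i$ for $i=1,2$, and $W^s(p_2)$ is dense in $V$. Proposition~\ref{prop:criterion} finishes the proof.\qed

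\subsection{Proof of Proposition~\ref{prop:criterion}}\label{sec:erg}

We use the theorem of Bonatti and Viana \cite{BV}. Let a $C^2$ diffeomorphism have an attracting set with a dominated splitting $E^{uu}\oplus E^{cs}$, where $E^{uu}$ is expanded. Suppose that in every strong unstable disc the points with $\limsup\frac1n\log\|Df^n|E^{cs}\|<0$ have positive Lebesgue measure. Then there are finitely many ergodic Gibbs $u$-states. They have negative exponents along $E^{cs}$, they are the physical measures, and their basins cover almost all of the trapping region.

We also use three standard facts \cite[Chapter 11]{BDV}. Supports of $u$-states consist of strong unstable leaves. Averages of the iterates of length measure on a strong unstable arc accumulate on $u$-states. Ergodic components of $u$-states are $u$-states.

Let $\Gamma$ be a piece of a strong unstable leaf over $[0,1]$. Then $f^n\Gamma$ consists of $N^n$ such pieces, and each of them has a contracting part as in Lemma~\ref{lem:basic}a). Strong unstable leaves have bounded curvature, so the distortion of $f^n$ in the coordinate $\omega$ is $1+o(1)$ on the preimage of each piece. Hence a random point of $\Gamma$ falls into the contracting part at any given time with conditional probability at least $1/(2N)$.

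Compare this with independent trials. For a subset $\Gamma_*\subset\Gamma$ of positive length and for every $n$, at least $n/(4N)$ of the first $n$ steps are contracting. The product of the Lipschitz constants is then at most $o(1)^{n/(4N)}(C/\lambda)^n\le2^{-n}$. So the theorem of Bonatti and Viana applies. Moreover, the stable manifold of each point of $\Gamma_*$ contains the ball of radius $1$ around it in its leaf $L_\theta$.

Let $\mu$ be an ergodic $u$-state. By Lemma~\ref{lem:basic}a) its support meets some $W^s(p_i)$, and so it contains $p_i$. Choose $\Gamma$ within distance $\frac13$ of the part of $W^u(p_i)$ over $[0,1]$ that starts at $p_i$, and such that almost every point of $\Gamma$ is $\mu$-typical. If an unstable graph crosses $W^s(p_i)$, then by the inclination lemma one of its iterates contains a piece within distance $\frac13$ of the same part of $W^u(p_i)$. This piece crosses the stable manifolds of the points of $\Gamma_*$. By absolute continuity of Pesin's stable lamination \cite{PS}, the graph meets $\cB(\mu)$ in positive length.

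If an open set meets $W^s(p_i)$, then it contains an open family of segments $\{v=\mathrm{const}\}$ that cross $W^s(p_i)$. By Fubini's theorem it meets $\cB(\mu)$ in positive volume. Applied to a typical leaf of another ergodic $u$-state, the previous paragraph also shows that $\mu$ is the only one whose support contains $p_i$. So there are at most $k$ ergodic $u$-states. Finally, the closure of $W^u(p_i)$ supports one, and it lies in $V_i$. Hence there are exactly $k$, with disjoint supports.\qed

\end{document}
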